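# Which singularities occur on character schemes of closed 3-manifolds?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapovich and Millson showed that every singularity over $\mathbb Q$ occurs, up to an uncontrolled smooth factor, on the character scheme of a closed 3-manifold. Their manifolds are non-orientable and not hyperbolic. We determine exactly which local rings over $\overline{\mathbb Q}$ occur at Zariski-dense representations, for every simple target group. For closed 3-manifolds they are the rings with at most as many relations as generators. For closed orientable 3-manifolds they are the local rings of critical loci. The manifold can always be taken hyperbolic, and in the orientable case an integral homology sphere.

## 1. Introduction

Let $k$ be a number field and $G$ a connected, absolutely almost simple $k$-group. Write $\mathfrak X(\Gamma)=\operatorname{Hom}(\Gamma,G)/\!/G$ for the character scheme of a finitely generated group $\Gamma$. All 3-manifolds are connected.

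A *germ* is the local ring $A$ of a $k$-scheme of finite type at a $k$-point. Write $A=R/I$, with $(R,\mathfrak m)$ a regular germ and $I\subset\mathfrak m^2$. The embedding dimension and the number of relations of $A$ are
$$e(A)=\dim R,\qquad r(A)=\dim_k I/\mathfrak mI .$$
Call $A$ *critical* if $A\cong R'/(\partial_1f,\dots,\partial_nf)$ for some regular germ $R'$, of any dimension $n$, and some $f\in R'$. The critical point need not be isolated.

A manifold $M$ *realizes* $A$ if there is a representation $\rho_0:\pi_1M\to G(k)$ with Zariski-dense image and a $k$-isomorphism $\mathcal O_{\mathfrak X(\pi_1M),[\rho_0]}\cong A$. Such an isomorphism extends to Zariski neighbourhoods.

### Previous results

Kapovich and Millson [KM, Theorem 1.1] proved that for $G=PO(3)$ every germ over $\mathbb Q$ is realized by a closed 3-manifold after multiplication by an unspecified power of $G$. For $SL_2$ they obtained this up to an étale covering [KM, Corollaries 1.3 and 1.5]. Their manifolds contain two-sided projective planes. They asked whether these results hold for closed hyperbolic manifolds, and for integral or rational homology spheres [KM, Question 8.2].

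For orientable manifolds, the earlier realization results known to me are special examples. They include non-quadratic singularities for hyperbolic manifolds [KM0], [KM, §8]. Recently Detcherry [De] found points of multiplicity two at abelian characters of Seifert rational homology spheres.

In the other direction, the character scheme of a closed orientable 3-manifold is known to be locally a critical locus at Zariski-dense representations. This follows from [PTVV, BBJ]; see also [AM].

### New results

**Theorem A.** *Let $G$ be split, for example $SL_n$ or $PGL_n$, and let $A$ be a germ.*

1. *A closed 3-manifold realizing $A$ exists if and only if $r(A)\le e(A)$. It can then be chosen hyperbolic and non-orientable. The same holds for $k=\mathbb Q$ and the compact form $G=PO(3)$, with the image of $\rho_0$ dense in $PO(3,\mathbb R)$.*
2. *If $A$ is critical, it is realized by a closed hyperbolic integral homology sphere. Conversely, if a closed orientable 3-manifold realizes $A$, then $A\otimes_k\overline{\mathbb Q}$ is critical.*

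Everything over $\overline{\mathbb Q}$ descends to a number field. So over $\overline{\mathbb Q}$ both parts are complete classifications. The new content is the existence statements.

**Corollary B.** *Let $G$ be split, $X$ a $k$-scheme of finite type, $x\in X(k)$, and $A=\mathcal O_{X,x}$.*

1. *The germ of $X\times\mathbb A^s$ at $(x,0)$ is realized by a closed 3-manifold, equivalently by a closed hyperbolic one, if and only if $s\ge r(A)-e(A)$.*
2. *There is a hyperbolic integral homology sphere $M$ such that a neighbourhood of $x$ in $X_{\rm red}$ is isomorphic to an open subset of $\mathfrak X(\pi_1M)_{\rm red}$. No smooth factor is needed.*
3. *The Milnor algebra of any isolated hypersurface singularity over $k$, for example $k[t]/(t^\ell)$, is the coordinate ring of a connected component of $\mathfrak X(\pi_1M)$ for some hyperbolic integral homology sphere $M$.*

We also answer the question of Kapovich and Millson as they posed it.

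**Theorem C.** *Theorem 1.1 and Corollaries 1.3 and 1.5 of [KM] remain true if $M$ is required to be closed hyperbolic. They become false if $M$ is required to be orientable, and in particular for integral or rational homology spheres.*

Theorem A is local and concerns Zariski-dense representations. In part 2, I do not claim that $\rho_0$ can be chosen unitary.

### Method

We first realize $A$ by an abstract group $\Gamma$ (§2). We then map a 3-manifold to $K(\Gamma,1)$ so that all obstruction classes survive, and remove the excess tangent vectors by Dehn surgery (§3). In the orientable case this requires a special class in $H_3(\Gamma,\mathbb Z)$, which we build from the function $f$ using $K_2$ (§4).

Section 2 adapts the idea of [Do, EM] that $SL_n(A)$ has deformation ring $A$. The principle that duality is the only obstruction has an analogue for finite quotients of 3-manifold groups in [SW].

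## 2. Group models of a germ

Let $V$ be the Lie algebra of $G$. The Killing form $\langle\,,\rangle$ identifies $V$ with its dual and defines our cup products.

We use the following standard facts; see [Si]. Let $\rho_0:\Gamma\to G(k)$ have Zariski-dense image. Its orbit is closed and its stabilizer in $G^{\rm ad}$ is trivial. By Luna's slice theorem, $\operatorname{Hom}(\Gamma,G)\to\mathfrak X(\Gamma)$ is a principal $G^{\rm ad}$-bundle near $[\rho_0]$. In particular this map is smooth at $\rho_0$, and the tangent space at $[\rho_0]$ is $H^1(\Gamma,V)$. Epimorphisms of groups induce closed immersions of character schemes.

Let $A$ be a germ or the completion of one, with tangent space $T_A$. Let $\operatorname{Ex}(A)$ be the space of square-zero $k$-algebra extensions $0\to k\to B\to A\to0$. For any presentation $A=R/I$ with $R$ regular,
$$\operatorname{Ex}(A)=(I/\mathfrak mI)^*\big/\{\text{restrictions of derivations }R\to k\}. \tag{1}$$
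Thus $\dim\operatorname{Ex}(A)=r(A)$.

A homomorphism $\rho:\Gamma\to G(A)$ with reduction $\rho_0$ defines linear maps
$$z:T_A\to H^1(\Gamma,V),\qquad o:\operatorname{Ex}(A)\to H^2(\Gamma,V).$$
Here $z(v)$ is the derivative of $\rho$ along $v$, and $o(B)$ is the pullback of the extension $1\to V\to G(B)\to G(A)\to1$. So $o(B)=0$ exactly when $\rho$ lifts to $G(B)$.

**Definition.** A *model* of a germ $A$ is a finitely generated group $\Gamma$ with a homomorphism $\rho:\Gamma\to G(A)$ such that:

- **(M1)** $\rho_0$ has Zariski-dense image, and $\mathbb Q[\Gamma]\to\operatorname{End}_k(V)$ is onto;
- **(M2)** the induced map $\mathcal O_{\mathfrak X(\Gamma),[\rho_0]}\to A$ is an isomorphism.

For a model, $\dim H^1(\Gamma,V)=e(A)$. Moreover $o$ is injective, since by (M2) a lift of $\rho$ to $G(B)$ gives a section of $B\to A$.

**Lemma 2.1.** *Let $(\Gamma,\rho)$ be a model of $A$, and let $p:\pi\to\Gamma$ be an epimorphism from a finitely generated group. If $\dim H^1(\pi,V)=e(A)$ and $p^*o$ is injective, then $\mathcal O_{\mathfrak X(\pi),[\rho_0p]}\cong A$.*

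*Proof.* Call this local ring $\mathcal O$. It surjects onto $A$, with kernel $\mathfrak a\subset\mathfrak m_{\mathcal O}^2$. Suppose $\mathfrak a\ne0$. Choose an ideal $\mathfrak b$ of codimension one in $\mathfrak a$ containing $\mathfrak m_{\mathcal O}\mathfrak a$. The extension $B=\mathcal O/\mathfrak b$ of $A$ is non-split, because $e(B)=e(A)$. Since $\operatorname{Hom}(\pi,G)\to\mathfrak X(\pi)$ is smooth at $\rho_0p$, the representation $\rho p$ lifts to $G(B)$. Hence $p^*o(B)=0$, a contradiction. ∎

For $G=PO(3)$ and $k=\mathbb Q$, every germ has a model. Indeed, [KM, Theorem 5.1 and Remark 5.2] give a Coxeter group $\Gamma$ and an isomorphism from a neighbourhood of the given point onto an open subscheme of $\mathfrak X(\Gamma)$. They also give a section of $\operatorname{Hom}(\Gamma,G)$ over it, whose value at that point has dense image in $PO(3,\mathbb R)$. The section supplies $\rho$, and (M1) follows from Burnside's theorem.

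Now let $G$ be split, with split maximal torus $T$. For each simple root $\alpha$ fix the standard homomorphism $\iota_\alpha:SL_2\to G$, defined over $\mathbb Q$. Let $x_\alpha(s)$ and $x_{-\alpha}(s)$ be the images of the elementary matrices, and let $h_\alpha(u)$ be the image of $\operatorname{diag}(u,u^{-1})$.

**Lemma 2.2.** *For split $G$, every germ $A$ has a model given by the inclusion of a perfect subgroup $\Gamma\subset G(A)$. We may require $\Gamma$ to contain any given finite subset of $\iota_\alpha(SL_2(A))$.*

*Proof.* Choose finitely many $u_j\in A$ such that $A$ is a localization of $\mathbb Z[u_j]$. After adding integers, we may assume that $u_j$ and $1+u_j$ are units. Let $U\subset A^\times$ be generated by $2$, $3$, the $u_j$ and the $1+u_j$. Let $A_0$ be the subring generated by $U$. The identity $2u=(1+u)^2-u^2-1$ shows that $A_0$ is additively generated by the squares of elements of $U$. Put
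$$\Gamma=\langle x_{\pm\alpha}(s):\alpha\text{ simple},\ s\in A_0\rangle .$$

This group is generated by the $x_{\pm\alpha}(1)$ and the $h_\alpha(U)$, so it is finitely generated. It is perfect because $[h_\alpha(2)^{\pm1},x_{\pm\alpha}(s)]=x_{\pm\alpha}(3s)$. Since $A$ is local, elementary matrices generate $SL_2(A)$. Enlarging the set of $u_j$ therefore gives the last assertion.

*Proof of (M1).* The $x_{\pm\alpha}(1)$ generate a Zariski-dense subgroup of $G(\mathbb Q)$. By Burnside's theorem, the image of $\mathbb Q[\Gamma]$ in $\operatorname{End}_k(V)$ contains all rational matrices. It is therefore the full matrix algebra over a subfield of $k$. That subfield contains the residues of $A_0$, so it equals $k$.

*Surjectivity in (M2).* List generators of $\Gamma$ as the $m$ constant elements $x_{\pm\alpha}(1)$, followed by $m'$ others. Include among the latter the $x_\alpha(s)$ for ring generators $s$ of $A_0$. The orbit of the constant $m$-tuple is closed and isomorphic to $G^{\rm ad}$. By reductivity, every regular function on $\{\text{this tuple}\}\times G^{m'}$ extends to an invariant function on $G^{m+m'}$. So the image of the local ring contains $A_0$, and hence is $A$.

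*Injectivity in (M2).* Let $C$ be an Artin local $k$-algebra with residue field $k$, and let $\sigma:\Gamma\to G(C)$ lift $\rho_0$. We show that a conjugate of $\sigma$ is induced by a $k$-homomorphism $A\to C$. This suffices: by smoothness, every Artin quotient of $\mathcal O_{\mathfrak X(\Gamma),[\rho_0]}$ arises from such a $\sigma$, and so factors through $A$.

The group $\Theta$ generated by the $h_\alpha(2)$ is Zariski dense in $T$, so $H^1(\Theta,V/\operatorname{Lie}T)=0$. By induction on the length of $C$, we can conjugate $\sigma$ so that $\sigma(\Theta)\subset T(C)$.

Let $\beta$ be plus or minus a simple root. In a faithful representation of $G$, the matrix $\sigma(x_\beta(s))-1$ is nilpotent. So $\ell(s)=\log\sigma(x_\beta(s))\in V\otimes C$ is defined and additive in $s$. For $\theta\in\Theta$, the number $\beta(\theta)$ is a power of $2$, whence
$$\operatorname{Ad}\sigma(\theta)\,\ell(s)=\beta(\theta)\ell(s).$$
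Distinct weights of $T$ are distinct on $\Theta$. Thus $\ell(s)$ lies in the $\beta$-root space, and $\sigma(x_\beta(s))=x_\beta(\varphi_\beta(s))$ for an additive map $\varphi_\beta:A_0\to C$. Conjugating by $\ker(T(C)\to T(k))$, we arrange that $\varphi_\alpha(1)=1$ for all simple $\alpha$.

For $u\in U$ put $w_\alpha(u)=x_\alpha(u)x_{-\alpha}(-u^{-1})x_\alpha(u)$. The element $\sigma(w_\alpha(u))$ carries the $\alpha$-root space to the $(-\alpha)$-root space. It is the image under $\iota_\alpha$ of a matrix with diagonal entries $1-\varphi_\alpha(u)\varphi_{-\alpha}(u^{-1})$, so these entries vanish. Consequently $\sigma(w_\alpha(u))=w_\alpha(\varphi_\alpha(u))$ and $\sigma(h_\alpha(u))=h_\alpha(\varphi_\alpha(u))$. Conjugation by $h_\alpha(u)$ now gives
$$\varphi_\beta(u^js)=\varphi_\alpha(u)^j\varphi_\beta(s),\qquad j=\langle\beta,\alpha^\vee\rangle .$$

Taking $\beta=\alpha$ shows that $\varphi_\alpha$ is a ring homomorphism, since squares of elements of $U$ span $A_0$. The vanishing above then gives $\varphi_{-\alpha}=\varphi_\alpha$. Two adjacent simple roots can be ordered so that $j=-1$, which gives $\varphi_\beta=\varphi_\alpha$. Thus all these maps are a single homomorphism $A_0\to C$ lifting the residue map. It extends to the localization $A$, and it is $k$-linear because $k/\mathbb Q$ is étale. ∎

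## 3. From models to manifolds

We use two theorems, both valid without orientability. A compact Haken manifold other than a ball is *excellent* if it is $P^2$-irreducible and boundary-irreducible, and every proper incompressible surface of Euler characteristic zero in it is boundary-parallel.

- **Myers** [My, Theorem 1.1]. Let $Z$ be a compact 3-manifold with no projective plane in its boundary. Every nonempty compact proper 1-manifold in $Z$ that meets each boundary sphere at least twice is homotopic rel boundary to one with excellent exterior.
- **Thurston** [Th]. An excellent manifold bounded by a torus has hyperbolic interior, and all but finitely many of its Dehn fillings are hyperbolic. (In the non-orientable case, apply the filling theorem to the orientation cover. A closed 3-manifold finitely covered by a hyperbolic one is hyperbolic [GMT].)

**Proposition 3.1.** *Let $(\Gamma,\rho)$ be a model of $A$.*

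*(a) If $r(A)\le e(A)$, then a closed non-orientable hyperbolic manifold realizes $A$.*

*(b) Suppose that $\Gamma$ is perfect and that some $c\in H_3(\Gamma,\mathbb Z)$ satisfies*
$$\text{for each }0\ne\xi\in\operatorname{Ex}(A)\text{ there is }v\in T_A\text{ with }(o(\xi)\cup z(v))(c)\ne0. \tag{$*$}$$
*Then a hyperbolic integral homology sphere realizes $A$.*

*Proof.* Consider closed manifolds $M$ with homomorphisms $p:\pi_1M\to\Gamma$. Let $\omega$ be the orientation character, and let $V^\omega$ be $V$ twisted by $\omega$. Call $(M,p)$ *admissible* if:

- in case (a), $(p,\omega)$ maps onto $\Delta:=\Gamma\times\{\pm1\}$ and $p^*o$ is injective;
- in case (b), $M$ is an oriented integral homology sphere, $p$ maps onto $\Delta:=\Gamma$, and $p_*[M]=c$.

In case (b), $(*)$ implies that $p^*o$ is injective. Since $H^2(\pi_1M,V)$ injects into $H^2(M,V)$, injectivity can be tested in either group.

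Put $d(M)=\dim H_1(M,V)=\dim H^1(M,V)$. For admissible pairs, $d(M)\ge e(A)$. By Lemma 2.1 it suffices to find a hyperbolic admissible pair with $d(M)=e(A)$.

We perform surgery only on orientation-preserving knots that are trivial in $\Gamma$. For such a knot, choose the map $M\to K(\Gamma,1)$ constant on a tubular neighbourhood, and extend it by a constant over the new solid torus. This preserves surjectivity onto $\Delta$. In the oriented case it also preserves $p_*[M]$.

**Step 1a: an admissible pair exists in case (a).** We first show that each nonzero $y\in H^2(\Gamma,V)$ pulls back nontrivially to some closed oriented 3-manifold.

Let $\Lambda=V\rtimes\Gamma$, as a discrete group. Let $\zeta\in H^1(\Lambda,V)$ be the class of the cocycle $(v,g)\mapsto v$. In the Hochschild–Serre spectral sequence, $y\cup\zeta\in H^3(\Lambda,k)$ is represented, up to sign, by the image of $y$ in
$$E_2^{2,1}=H^2(\Gamma,\operatorname{Hom}_{\mathbb Q}(V,k)).$$
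This image is nonzero. Indeed, $k$ is a direct factor of $k\otimes_{\mathbb Q}k$, so $V\cong\operatorname{Hom}_k(V,k)$ is a direct summand of the coefficient module.

The only differential into this position is $d_2:E_2^{0,2}\to E_2^{2,1}$. It vanishes, because the automorphism $(v,g)\mapsto(2v,g)$ acts by $4$ on its source and by $2$ on its target. Hence $y\cup\zeta\neq0$. Every class in $H_3(\Lambda,\mathbb Z)$ is represented by a closed oriented 3-manifold. So $y\cup\zeta$, and with it $y$, is nonzero on such a manifold.

As $\operatorname{Ex}(A)$ is finite-dimensional, $p^*o$ is injective on a finite connected sum of these manifolds. Add copies of $S^1\times S^2$ to make $p$ onto. Then add a non-orientable $S^2$-bundle over $S^1$, mapped trivially to $\Gamma$. The result is admissible.

**Step 1b: an admissible pair exists in case (b).** Represent $c$ by a closed oriented manifold $M_0$, and add copies of $S^1\times S^2$ to make $p$ onto. Write $M_0$ as integral surgery on a link $J=J_1\cup\dots\cup J_m\subset S^3$.

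Since $\Gamma$ is perfect, the commutator subgroup of $\pi_1(S^3\setminus J)$ maps onto $\Gamma$. So there are disjoint knots $J_i'\subset S^3\setminus J$, trivial in $\Gamma$, with $J_i'$ homologous to the meridian of $J_i$. By crossing changes among the $J_i'$, make their mutual linking numbers zero. Give them framing zero. The linking matrix of the combined link has block form $\left(\begin{smallmatrix}*&1\\1&0\end{smallmatrix}\right)$, which is unimodular. Surgery on the $J_i'$ therefore turns $M_0$ into an admissible homology sphere.

**Step 2: the effect of one surgery.** Let $(M,p)$ be admissible, and let $N=\ker(\pi_1M\to\Delta)$. A knot representing $\gamma\in N$ defines maps
$$a_\gamma:V\to H_1(M,V),\qquad a'_\gamma:V^\omega\to H_1(M,V^\omega),\qquad v\mapsto[\gamma\otimes v].$$
They coincide in case (b). Let $E$ be the knot exterior, with meridian $\mu$ and longitude $\lambda$. Let $M_q$ be its filling along $\mu+q\lambda$. In case (b) we use the Seifert longitude, so every $M_q$ is admissible.

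*Claim. Suppose that $\ker a_\gamma=\ker a'_\gamma=V_0$, and that the Killing form is nondegenerate on $V_0$. Then for all but finitely many $q$,*
$$d(M_q)=d(M)-\operatorname{codim}V_0. \tag{2}$$

Let $L$ be the kernel of $H_1(\partial E,V)=V\mu\oplus V\lambda\to H_1(E,V)$. Filling along a slope kills the corresponding copy of $V$ in $H_1(E,V)$, so
$$d(M_q)=\dim H_1(E,V)-\dim V+\dim\bigl(L\cap V(\mu+q\lambda)\bigr). \tag{3}$$
The filling $q=0$ is $M$. Hence the projection of $L$ to $V\lambda$ is $(\ker a_\gamma)\lambda=V_0\lambda$.

Next consider the exact sequence
$$H_2(E,V)\to H_2(M,V)\xrightarrow{\ j\ }H_2(M,E;V)=V\to H_1(E,V), \tag{4}$$
whose last map is $v\mapsto v\mu$. Under Poincaré duality $H_2(M,V)\cong H_1(M,V^\omega)^*$, the map $j$ is, up to sign, the transpose of $a'_\gamma$. Therefore $L\cap V\mu=V_0^\perp\mu$.

Since $V=V_0\oplus V_0^\perp$, there is $S\in\operatorname{End}(V_0)$ with
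$$L=\{v\lambda+(Sv+v')\mu:\ v\in V_0,\ v'\in V_0^\perp\}.$$
For $q\ne0$ this gives $L\cap V(\mu+q\lambda)\cong\ker(1-qS)$, which is zero for all but finitely many $q$. Comparing with $q=0$ in (3) proves the claim.

In case (a) we must also preserve admissibility. Choose a subspace $P\subset H_2(M,V)$ of dimension $r(A)$ that pairs perfectly with $p^*o(\operatorname{Ex}(A))$. Let $P^\perp\subset H_1(M,V^\omega)$ be its annihilator. Suppose that
$$\operatorname{im}a'_\gamma\subset P^\perp. \tag{5}$$
Then $j(P)=0$, so by (4) $P$ comes from $H_2(E,V)$. Thus $p^*o$ remains injective on $E$, and every $M_q$ is admissible.

**Step 3: lowering $d(M)$.** Suppose $d(M)>e(A)$. Then
$$W=\ker\bigl(H_1(M,V)\to H_1(\Gamma,V)\bigr)\neq0.$$
The exact sequence
$$N^{\rm ab}\otimes V\to H_1(M,V)\to H_1(\Delta,V)=H_1(\Gamma,V)\to0$$
shows that the images of the $a_\gamma$ span $W$.

The map $\gamma\mapsto a_\gamma$ is additive. Conjugating $\gamma$ precomposes $a_\gamma$ with the action of $\Delta$ on $V$. By (M1), the $\mathbb Q$-span of the $a_\gamma$ is a right $\operatorname{End}_k(V)$-submodule of $\operatorname{Hom}_k(V,W)$. Every such submodule is $\operatorname{Hom}_k(V,W_1)$ for a subspace $W_1$, and here $W_1=W$. So every linear map $V\to W$ has a positive integer multiple of the form $a_\gamma$.

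In case (b), choose $a_\gamma$ of rank one, with kernel a nondegenerate hyperplane $V_0$. By (2), a surgery lowers $d$ by one.

In case (a), $H_1(\Delta,V^\omega)=0$, since the central element $(1,-1)$ acts by $-1$. So the images of the $a'_\gamma$ span $W'=H_1(M,V^\omega)$. The same central element and (M1) show that $\mathbb Q[\Delta]$ maps onto $\operatorname{End}_k(V)\times\operatorname{End}_k(V^\omega)$. The preceding argument then shows that the pairs $(a_\gamma,a'_\gamma)$ form a subgroup with $\mathbb Q$-span
$$\operatorname{Hom}_k(V,W)\times\operatorname{Hom}_k(V^\omega,W').$$

Zariski density gives $H_0(M,V)=H_3(M,V)=0$. Since $\chi(M)=0$,
$$\dim W'=\dim H_2(M,V)=d(M)>e(A)\ge r(A).$$
Thus $P^\perp\ne0$. We can therefore choose $\gamma$ so that $a_\gamma$ and $a'_\gamma$ have rank one, share a nondegenerate kernel, and satisfy (5). Again a surgery lowers $d$ by one and preserves admissibility.

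**Step 4: hyperbolicity.** Repeat Step 3 until $d(M)=e(A)$. By Myers' theorem, $M$ contains a null-homotopic knot with excellent exterior. For this knot $a_\gamma=a'_\gamma=0$, so (5) holds and (2) applies with $V_0=V$. For large $q$, the manifold $M_q$ is admissible and hyperbolic, and $d(M_q)=e(A)$. ∎

## 4. The homology class of a critical locus

We now construct a class satisfying $(*)$. The first step turns an exact differential into a relation in $K_2$.

**Lemma 4.1.** *Let $B$ be a commutative ring essentially of finite type over $\mathbb Q$. Let $a_i\in B$ and $u_i\in B^\times$ satisfy $a_i^2=0$ and $\sum a_i\,du_i/u_i\in dB\subset\Omega^1_{B/\mathbb Q}$. Then $\sum\{1+a_i,u_i\}=0$ in $K_2(B)$.*

*Proof.* For a presheaf of spectra $\mathcal E$, let $\mathcal F_{\mathcal E}$ be the homotopy fibre of $\mathcal E\to\mathbb H_{\rm cdh}(-,\mathcal E)$. Cyclic homology is taken over $\mathbb Q$. We use the following results of Cortiñas, Haesemeyer, Schlichting and Weibel [CHSW], as stated in [CHW, Theorems 1.2, 1.6, 2.2 and Proposition 2.1].

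- There is a natural isomorphism $\pi_2\mathcal F_K\cong\pi_1\mathcal F_{HC}$. Call this functor $\Phi$. It maps naturally to both $K_2$ and $HC_1$.
- Periodic cyclic homology $HP$ satisfies cdh descent.
- The Hodge decompositions of $HC$ and $HP$ pass to their cdh versions, and
$$\pi_n\mathbb H_{\rm cdh}(Y,HC^{(i)})=\mathbb H^{2i-n}_{\rm cdh}(Y,\Omega^{\le i}),\qquad \pi_n\mathbb H_{\rm cdh}(Y,HP^{(i)})=\mathbb H^{2i-n}_{\rm cdh}(Y,\Omega^\bullet).$$

Take $Y=\operatorname{Spec}B$, $i=1$ and $n=2$. The two displayed groups then agree, as both are the sections of the cdh sheaf $\ker(d:\mathcal O\to\Omega^1)$. So the composite
$$HP_2^{(1)}(B)\to HC_2^{(1)}(B)\to\pi_2\mathbb H_{\rm cdh}(Y,HC^{(1)})$$
is an isomorphism, and its second arrow is onto. By the long exact sequence of the fibre, the summand $\Phi^{(1)}=\pi_1\mathcal F_{HC^{(1)}}$ of $\Phi$ satisfies
$$\Phi^{(1)}(B)\hookrightarrow HC_1(B)=\Omega_B^1/dB. \tag{6}$$

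Now put $S=\mathbb Q[u^{\pm1}]$ and $C=S[\varepsilon]/(\varepsilon^2)$. The cdh topology does not distinguish $C$ from $S$. Hence the kernel of the split surjection $\Phi(C)\to\Phi(S)$ maps isomorphically onto both
$$\ker(K_2(C)\to K_2(S))\qquad\text{and}\qquad\ker(HC_1(C)\to HC_1(S))\cong\varepsilon\,\Omega^1_S .$$
Since $HC_1=HC_1^{(1)}$, this kernel lies in $\Phi^{(1)}(C)$.

Let $\theta$ be its element corresponding to $\{1+\varepsilon,u\}$. The endomorphism $u\mapsto u^2$ doubles $\theta$. The only forms in $\varepsilon\Omega^1_S$ that it doubles are the multiples of $\varepsilon\,du/u$. So $\theta$ maps to $\kappa\varepsilon\,du/u$ for some $\kappa\in\mathbb Q$.

Let $\theta_i\in\Phi^{(1)}(B)$ be the image of $\theta$ under $\varepsilon\mapsto a_i$, $u\mapsto u_i$. Then $\sum\theta_i$ maps to $\kappa\sum a_i\,du_i/u_i=0$ in $\Omega^1_B/dB$. By (6), $\sum\theta_i=0$. Its image in $K_2(B)$ is $\sum\{1+a_i,u_i\}$. ∎

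Write $h(u)=\operatorname{diag}(u,u^{-1})$. For units $a,b$ of a commutative $\mathbb Q$-algebra $B$, let $\tau(a,b)\in H_2(SL_2(B),\mathbb Q)$ be the class of the bar cycle $[h(a)|h(b)]-[h(b)|h(a)]$. It is bimultiplicative in $a$ and $b$. The next lemma is Steinberg's classical computation; compare [Mi, §9].

**Lemma 4.2.** *If $a+b=1$, then $\tau(a,b)=0$.*

*Proof.* It suffices to show that lifts of $h(a)$ and $h(b)$ commute in every central extension of $SL_2(B)$ by $\mathbb Q$.

The commutator pairing on the upper unipotent subgroup is biadditive. It is invariant under $h(2)$, which multiplies both arguments by $4$, so it vanishes. The preimage of that subgroup is therefore a $\mathbb Q$-vector space. The $4$-eigenspace of $h(2)$ in it gives additive lifts $x(s)$ of the upper elementary matrices. Similarly the $\frac14$-eigenspace gives additive lifts $y(s)$ of the lower ones.

Put $w(u)=x(u)y(-u^{-1})x(u)$, so that $w(u)^{-1}=w(-u)$. Its image in $SL_2(B)$ inverts $h(2)$, so it exchanges the two eigenspaces:
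$$w(u)x(s)w(u)^{-1}=y(-u^{-2}s),\qquad w(u)y(s)w(u)^{-1}=x(-u^2s).$$
Conjugating $w(-1)$ by itself gives $w(-1)=y(1)x(-1)y(1)$. For $a+b=1$ we obtain
$$\begin{aligned}w(a)w(-1)w(b)&=x(-a^2)\,w(a)x(-1)w(b)\,x(-b^2)\\&=x(ab)\,y(-a^{-1}-b^{-1})\,x(ab)=w(ab).\end{aligned}$$
This is symmetric in $a$ and $b$. So the lifts $w(a)w(-1)$ and $w(b)w(-1)$ of $h(a)$ and $h(b)$ commute. ∎

**Proposition 4.3.** *If $G$ is split and $A$ is critical, then $A$ has a model with $\Gamma$ perfect and a class $c\in H_3(\Gamma,\mathbb Z)$ satisfying $(*)$.*

*Proof.* Write $A=R/I$ with $I=(\partial_1f,\dots,\partial_nf)$, where the derivatives are taken with respect to regular parameters $t_1,\dots,t_n$ of $R$. Put $B=R/\mathfrak mI$, and let $a_i\in B$ be the image of $\partial_if$. Then $a_i^2=a_it_i=0$. Since $k$ is algebraic over $\mathbb Q$,
$$\sum_i a_i\frac{d(1+t_i)}{1+t_i}=\sum_i a_i\,dt_i=df\qquad\text{in }\Omega^1_{B/\mathbb Q}.$$
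Lemma 4.1 gives $\sum\{1+a_i,1+t_i\}=0$ in $K_2(B)$.

For a local ring with infinite residue field, $K_2(B)$ is the quotient of $B^\times\otimes B^\times$ by the elements $a\otimes(1-a)$ [vdK, NS]. Lemma 4.2 therefore gives $\sum\tau(1+a_i,1+t_i)=0$.

Fix a simple root $\alpha$, and put $\mu_i=h_\alpha(1+a_i)$ and $\lambda_i=h_\alpha(1+t_i)$. There are an integer $m\ge1$ and an integral 3-chain $\tilde c$ in the normalized bar complex of $\iota_\alpha(SL_2(B))$ with
$$\partial\tilde c=m\sum_i\bigl([\mu_i|\lambda_i]-[\lambda_i|\mu_i]\bigr).$$
Each $\mu_i$ maps to $1$ in $G(A)$, so the image $c$ of $\tilde c$ is a cycle. By Lemma 2.2, choose a perfect model $\Gamma\subset G(A)$ containing all entries of $c$.

We now compute the pairing in $(*)$. The classes $o(\xi)$ and $z(v)$ are restricted from $G(A)$, so we may work there. The kernel of $G(B)\to G(A)$ is $V\otimes(I/\mathfrak mI)$. Choose a set-theoretic section $s$ of this map with $s(1)=1$. Define a 1-cochain $b$ on $G(B)$, with values in the kernel, by $g=b(g)s(\bar g)$. The extension cocycle of $s$ pulls back to $-\delta b$ on $G(B)$.

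Let $\eta\in V$ be the derivative of $h_\alpha$ at $1$. Regard $v\in T_A$ as a derivation $R\to k$ that kills $I$. Then
$$b(\mu_i)=\eta\otimes a_i,\qquad z(v)(\mu_i)=0,\qquad z(v)(\lambda_i)=v(t_i)\eta .$$
If $\varphi\in(I/\mathfrak mI)^*$ represents $\xi\in\operatorname{Ex}(A)$, it follows that
$$(o(\xi)\cup z(v))(c)=-(\varphi b\cup z(v))(\partial\tilde c)=-m\langle\eta,\eta\rangle\sum_i\varphi(a_i)\,v(t_i). \tag{7}$$
Here $\langle\eta,\eta\rangle\ne0$.

Suppose that (7) vanishes for all $v\in T_A$. The vectors $(v(t_i))_i$ form the kernel of the Hessian of $f$ at the closed point. The Hessian is symmetric, so $(\varphi(a_i))_i$ lies in its image. In other words, some derivation $R\to k$ takes the value $\varphi(a_i)$ on $\partial_if$ for every $i$. The $a_i$ span $I/\mathfrak mI$, so $\xi=0$ by (1). This proves $(*)$. ∎

## 5. Proofs of Theorem A and Corollary B

**Existence.** Part 1 follows from Proposition 3.1(a) and the models of §2. Part 2 follows from Propositions 4.3 and 3.1(b).

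**Necessity in part 1.** Suppose that a closed manifold $M$ realizes $A$. Smoothness of $\operatorname{Hom}(\pi_1M,G)\to\mathfrak X(\pi_1M)$ gives a section over the completion $\hat A$ through $\rho_0$. As in §2, the resulting map $o:\operatorname{Ex}(\hat A)\to H^2(\pi_1M,V)$ is injective.

The orientation-preserving subgroup also has Zariski-dense image, so $H^0(M,V)=H^3(M,V)=0$. Since $\chi(M)=0$,
$$r(A)\le\dim H^2(M,V)=\dim H^1(M,V)=e(A).$$

**Necessity in part 2.** We recall the known argument, which works over $\overline{\mathbb Q}$ or $\mathbb C$. Let $M=U_0\cup_\Sigma U_1$ be a Heegaard splitting of a closed oriented manifold. Near $[\rho_0]$, the scheme $\mathfrak X(\pi_1\Sigma)$ is smooth, with an algebraic symplectic form given by the cup product [Go, Si]. The subschemes $\mathfrak X(\pi_1U_i)$ are smooth of half its dimension. They are isotropic because $H^2(U_i)=0$, and hence Lagrangian.

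By van Kampen's theorem and the principal bundle property of §2, their scheme-theoretic intersection near $[\rho_0]$ is $\mathfrak X(\pi_1M)$. Over an algebraically closed field of characteristic zero, an intersection of two smooth algebraic Lagrangians is Zariski locally the critical locus of a regular function on a smooth scheme [PTVV], [BBJ, §6]. This completes the proof of Theorem A. ∎

**Proof of Corollary B.** Multiplying by $\mathbb A^s$ preserves $r$ and adds $s$ to $e$, which gives part 1. Part 3 is Theorem A(2) for Artinian $A$.

For part 2, we may assume that $X\subset\mathbb A^n$ is defined by $g_1,\dots,g_m$. Put $f=\sum c_ig_i^2$ with general $c_i\in k$. Then $X\subset\operatorname{Crit}(f)$, and by Bertini's theorem $\{f=0\}$ is smooth outside $X$. The function $f$ is locally constant on $\operatorname{Crit}(f)_{\rm red}$, so near $x$ every critical point lies on $\{f=0\}$. Hence $\operatorname{Crit}(f)_{\rm red}=X_{\rm red}$ near $x$. Apply Theorem A(2). ∎

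## 6. Proof of Theorem C

**Hyperbolic manifolds.** The open sets in [KM] contain a whole power of $G$ as a factor, so we need a global statement. The following lemma is in the spirit of Kawauchi's imitations [Ka].

**Lemma 6.1.** *For every closed 3-manifold $M$ there are a closed hyperbolic manifold $M^*$ and an epimorphism $\pi_1M^*\to\pi_1M$ with perfect kernel. It identifies $\operatorname{Hom}(\pi_1M,G)$ with an open and closed subscheme of $\operatorname{Hom}(\pi_1M^*,G)$.*

*Proof.* Apply Myers' theorem to two trivial arcs in the complement of a ball in $M$. The ball together with neighbourhoods of the new arcs is a genus two handlebody $H$ with excellent exterior, and $\pi_1H\to\pi_1M$ is trivial. Apply the theorem again to get a null-homotopic knot in $H$ with excellent exterior in $H$. The exterior of this knot in $M$ is a union of two excellent manifolds along a closed genus two surface, so it is excellent [My, Lemma 2.1].

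Let $\lambda$ be the longitude that bounds a Seifert surface in $H$. Let $M^*$ be a hyperbolic filling along $\mu+q\lambda$. Both $\mu$ and $\lambda$ are trivial in $\pi_1M$, which gives the epimorphism.

Its kernel $Q$ is the fundamental group of the manifold obtained from the universal cover of $M$ by surgery on all lifts of the knot. The first homology of the complement of these lifts is generated by meridians. The lifted longitudes are null-homologous there, since the Seifert surface lifts to disjoint copies of $H$. The fillings therefore kill all first homology, so $Q$ is perfect.

Let $C$ be an Artin local ring with residue field $F$. A representation into $G(C)$ whose reduction kills $Q$ sends $Q$ into the nilpotent group $\ker(G(C)\to G(F))$, and so also kills $Q$. The closed immersion of representation schemes thus induces isomorphisms on completed local rings. Hence it is open. ∎

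This immersion is equivariant and preserves the images of representations. Applying it to the manifolds of [KM] proves the first assertion of Theorem C.

**Orientable manifolds.** Take $X=\{xy=0\}$ with the origin as base point. Suppose that one of the statements of [KM] held for it with $M$ orientable. By §5, and smoothness of $\operatorname{Hom}\to\mathfrak X$, the ring $\mathbb C[[x,y,t_1,\dots,t_s]]/(xy)$ would be the completed local ring of a critical locus for some $s$.

By the formal splitting lemma and a change of coordinates, there would be $f\in\mathbb C[[x,y,t_1,\dots,t_s]]$ with $f(0)=0$ whose partial derivatives generate $(xy)$. All these derivatives vanish on $\{x=0\}$, so $x^2$ divides $f$. Likewise $y^2$ divides $f$. Then every partial derivative has order at least three, and they cannot generate $(xy)$. This contradiction proves the second assertion. ∎

## References

- **[AM]** M. Abouzaid, C. Manolescu, *A sheaf-theoretic model for SL(2,C) Floer homology*, J. Eur. Math. Soc. 22 (2020).
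- **[BBJ]** C. Brav, V. Bussi, D. Joyce, *A Darboux theorem for derived schemes with shifted symplectic structure*, J. Amer. Math. Soc. 32 (2019).
- **[CHSW]** G. Cortiñas, C. Haesemeyer, M. Schlichting, C. Weibel, *Cyclic homology, cdh-cohomology and negative K-theory*, Ann. of Math. 167 (2008).
- **[CHW]** G. Cortiñas, C. Haesemeyer, C. Weibel, *K-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst*, J. Amer. Math. Soc. 21 (2008).
- **[De]** R. Detcherry, *Small Seifert 3-manifolds with non-reduced SL₂(C)-character scheme*, arXiv:2602.08760.
- **[Do]** K. Dorobisz, *The inverse problem for universal deformation rings and the special linear group*, Trans. Amer. Math. Soc. 368 (2016).
- **[EM]** T. Eardley, J. Manoharmayum, *The inverse deformation problem*, Compos. Math. 152 (2016).
- **[GMT]** D. Gabai, R. Meyerhoff, N. Thurston, *Homotopy hyperbolic 3-manifolds are hyperbolic*, Ann. of Math. 157 (2003).
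- **[Go]** W. Goldman, *The symplectic nature of fundamental groups of surfaces*, Adv. Math. 54 (1984).
- **[Ka]** A. Kawauchi, *An imitation theory of manifolds*, Osaka J. Math. 26 (1989).
- **[KM0]** M. Kapovich, J. Millson, *On the deformation theory of representations of fundamental groups of compact hyperbolic 3-manifolds*, Topology 35 (1996).
- **[KM]** M. Kapovich, J. Millson, *On representation varieties of 3-manifold groups*, Geom. Topol. 21 (2017). Numbering follows arXiv:1303.2347.
- **[Mi]** J. Milnor, *Introduction to Algebraic K-Theory*, Princeton, 1971.
- **[My]** R. Myers, *Excellent 1-manifolds in compact 3-manifolds*, Topology Appl. 49 (1993).
- **[NS]** Yu. Nesterenko, A. Suslin, *Homology of the general linear group over a local ring, and Milnor's K-theory*, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989).
- **[PTVV]** T. Pantev, B. Toën, M. Vaquié, G. Vezzosi, *Shifted symplectic structures*, Publ. Math. IHÉS 117 (2013).
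- **[Si]** A. Sikora, *Character varieties*, Trans. Amer. Math. Soc. 364 (2012).
- **[SW]** W. Sawin, M. M. Wood, *Finite quotients of 3-manifold groups*, Invent. Math. 237 (2024).
- **[Th]** W. Thurston, *Three-dimensional manifolds, Kleinian groups and hyperbolic geometry*, Bull. Amer. Math. Soc. 6 (1982).
- **[vdK]** W. van der Kallen, *The K₂ of rings with many units*, Ann. Sci. École Norm. Sup. 10 (1977).
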